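# Bounded fluctuations of near-critical avalanches, and the one-arm probability up to constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lam and Nolin proved laws of large numbers for the number of clusters surrounding a site in volume-frozen percolation and in forest fires without recovery. We prove their conjecture that both counts have bounded fluctuations, and we obtain exponential tails. For frozen percolation we also remove their spatial cutoff, which settles a second conjecture of theirs. A main step is the estimate $\pi_1(n)\asymp n^{-5/48}$ for the one-arm probability of critical site percolation on the triangular lattice.

## 1. Results

Let $\mathbb T=\mathbb Z+e^{i\pi/3}\mathbb Z$ be the triangular lattice. Let $B_n(z)$ be the set of sites in $z+[-n,n]^2$, with $B_n=B_n(0)$ and $B_\infty=\mathbb T$. Sites have independent exponential birth times of mean 1. The set $\omega(t)$ of sites born by time $t$ is a Bernoulli percolation, critical at $t_c=\log 2$. We consider two processes in a box $D=B_M$.

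* **Frozen percolation (FP), $M\le\infty$.** A site becomes occupied at its birth time, unless it is adjacent to an occupied cluster with at least $N$ sites. In that case it stays vacant forever. Clusters with at least $N$ sites are *frozen*.
* **Forest fire without recovery (FF), $M<\infty$.** A site becomes occupied at its birth time. Each site is ignited at rate $\zeta$. When an occupied site is ignited, its occupied cluster becomes *burnt*, and these sites are never occupied again.

The *hole* $\Lambda(\Gamma)$ of a finite connected set $\Gamma$ is the component of $0$ in $\mathbb T\setminus\Gamma$; it is empty if $0\in\Gamma$. We say that $\Gamma$ *surrounds* $0$ if its hole is finite. Set

$$(m,a)=\left(N^{48/91},\ \tfrac{96}{5}\right)\ \text{in FP},\qquad (m,a)=\left(\zeta^{-48/55},\ \tfrac{96}{41}\right)\ \text{in FF}.$$

### Previous results

Van den Berg and Nolin analysed any fixed number of successive freezings or burnings around $0$ [BN1, BN2]. The work of van den Berg, Kiss and Nolin [BKN] shows that in full-plane FP their number tends to infinity.

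The best count known to me is that of Lam and Nolin [LN, Theorems 1.1 and 1.4]. They work in boxes of size comparable to a characteristic length $m_\infty=m^{1+o(1)}$. There the number of frozen or burnt clusters surrounding $0$ is, in probability,
$$(1+o(1))\frac{\log\log m}{\log a}.$$
For full-plane FP they count only the clusters contained in such a box. In [LN, §1.3.3] they conjecture that the error term is tight and that this cutoff is unnecessary.

One obstacle they identify is the possibility of logarithmic corrections to arm probabilities. Du, Gao, Li and Zhuang [DGLZ] have since excluded these for polychromatic arms, answering most of Schramm's Problem 3.1 in [Sc]. They leave open the case of the critical one-arm probability $\pi_1(n)$, for which the known estimate is $n^{-5/48+o(1)}$ [LSW1].

### New results

**Theorem 1.** Fix $K\ge1$ and let $M\ge m/K$. In FP, let $\mathcal F$ be the set of all frozen clusters surrounding $0$ in the final configuration; $M=\infty$ is allowed. In FF, let $\mathcal F$ be the set of burnt clusters surrounding $0$ and contained in $B_{Km}$; this is all of them if $M\le Km$.

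There are $c,C,m_0>0$, depending only on $K$, such that for $m\ge m_0$ and $j\ge1$,
$$\mathbb P\Big(|\mathcal F|\ge \frac{\log\log m}{\log a}+j\Big)\le Ce^{-cj},\qquad
\mathbb P\Big(|\mathcal F|\le \frac{\log\log m}{\log a}-j\Big)\le Ce^{-ca^j}.$$

Thus
$$|\mathcal F|-\frac{\log\log N}{\log(96/5)}\quad\text{(FP)},\qquad |\mathcal F|-\frac{\log\log(1/\zeta)}{\log(96/41)}\quad\text{(FF)}$$
are tight and have bounded moments of every order. Since $|\mathcal F|$ is an integer, neither can converge to a constant.

**Theorem 2.** Consider FP with $N$ large. If $k\ge2$ and $B_{km}(z)\subset D$, the probability that an occupied cluster ever joins $B_m(z)$ to the complement of $B_{(k-1)m}(z)$ is at most $Ce^{-ck}$.

**Theorem 3.** For critical site percolation on $\mathbb T$, $\pi_1(n)\asymp n^{-5/48}$.

The length $m_\infty$ satisfies $m_\infty^2\pi_1(m_\infty)\asymp N$ in FP and $\zeta\asymp\pi_4(m_\infty)/\pi_1(m_\infty)$ in FF, where $\pi_4(n)\asymp n^{-5/4}$ by [DGLZ]. Theorem 3 therefore gives $m_\infty\asymp m$, so Theorem 1 implies both main theorems of [LN]. The removal of the cutoff for FF is not proved here.

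## 2. Known results used

Constants $c,C>0$ may change from line to line. Let $\theta(t)$ be the percolation probability of $\omega(t)$, and let $L(t)$ be its characteristic length. We use the FKG and BK–Reimer inequalities and the following facts. Items (P1) and (P2) are classical [Ke, No, SW].

**(P1)** For $n\le RL(t)$, a $4n\times n$ rectangle is crossed lengthwise in either prescribed colour with probability at least $c(R)$ (RSW). For $t>t_c$, it has an occupied lengthwise crossing with probability at least $1-Ce^{-cn/L(t)}$. The same holds for vacant crossings when $t<t_c$.

**(P2)** Arm probabilities are quasi-multiplicative. Up to scale $RL(t)$ they are comparable to their critical values, with constants depending on $R$. In this range, six disjoint arms, not all of one colour, cross $B_{n'}\setminus B_n$ with probability at most $C(R)(n/n')^{5/2}$. Also $\theta(t)\asymp\pi_1(L(t))$ as $t\downarrow t_c$.

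**(P3)** $L(t)\asymp|t-t_c|^{-4/3}$ as $t\to t_c$ [DGLZ].

**(P4)** Let $V_n$ be the size of the largest cluster of $\omega(t)\cap B_n$. For $t>t_c$, we have $\frac12<V_n/(\theta(t)|B_n|)<\frac32$ with probability at least $1-CL(t)/n$ [LN, Lemma 2.1]. For $t\le t_c$, we have $\mathbb P(V_n\ge xn^2\pi_1(n))\le Ce^{-cx}$ [BCKS].

**(P5)** *Impurities* ([LN, Lemma 2.4 and Propositions 2.5–2.7], extending [BN2]). Let each site $v$ independently carry either nothing or an impurity $B_{\rho_v}(v)$, where for $n\ge0$
$$\mathbb P(v\text{ has an impurity with }\rho_v\ge n)\le \upsilon\,\ell^{-55/48}(n\vee1)^{-41/48}e^{-cn/\ell}.$$
Make all impurities vacant in an independent copy of $\omega(t)$, where $L(t)\asymp\ell$. This model satisfies FKG. If $\upsilon$ is small enough, then:

1. For $n\le C\ell$, a $2n\times n$ rectangle has an occupied lengthwise crossing with probability at least $c$.
2. For $t>t_c$ and all $n$, this probability is at least $1-Ce^{-c\sqrt{n/\ell}}$.
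3. For $t>t_c$, with probability at least $1-C\ell/n$, the box $B_n$ contains a connected occupied set of at least $\frac12\theta(t)|B_n|$ sites which includes a circuit around $B_{n/2}$.
4. Some single impurity crosses $B_{2n}\setminus B_n$ with probability at most $C\upsilon$.

## 3. The one-arm probability

Lawler, Schramm and Werner [LSW1] obtained the exponent $5/48$ from the eigenfunction $\sin(\vartheta/4)^{1/3}$ of a diffusion associated with radial SLE$_6$. We perturb this function into a subsolution and a supersolution for the *discrete* exploration. Notation in this section is local to it.

Percolation is critical here, and sites are identified with closed hexagons. A *domain* $\Omega$ is the interior of a finite union of hexagons, assumed connected, simply connected and containing $0$. It is a Jordan domain. Let $\phi:\mathbb D\to\Omega$ be conformal with $\phi(0)=0$. Let $r=|\phi'(0)|$, which we assume large.

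The boundary point $\phi(e^{ix})$ has *angle* $x$. For $|w|=1$, put
$$U(w,s)=\phi\big(\{w'\in\overline{\mathbb D}:|w'-w|\le s\}\big).$$
We use Koebe's theorems and Beurling's estimate:
$$\operatorname{diam}\phi^{-1}(E)\le C(\operatorname{diam}E/r)^{1/2}\quad\text{for connected }E\subset\Omega.\tag{3.1}$$
In particular, preimages of hexagons have diameter $O(r^{-1/2})$. All constants below are uniform in $\Omega$.

### 3.1 A uniform rate in Cardy's formula

The first lemma is a conformally invariant form of RSW, in the spirit of [KeS].

**Lemma 4.** For $r^{-1/3}\le s\le s'\le1$, occupied hexagons of $\Omega$ join $U(w,s)$ to the complement of $U(w,s')$ with probability at most $C(s/s')^c$.

*Proof.* Let $R$ be a large constant and $s\le u\le s'/R$. The crosscuts $\phi(\mathbb D\cap\{|w'-w|=v\})$, for $u\le v\le Ru$, form a family of modulus at least $\pi^{-1}\log R$. Let $d$ be the infimum of their diameters. By (3.1), $d\ge1$.

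Suppose a curve of diameter $d'$ meets all their closures. Then each crosscut has length at least $d$ inside one fixed disc of radius $d+d'$. Hence $\pi^{-1}\log R\le\pi(1+d'/d)^2$.

So any such curve meets a fixed crosscut of diameter at most $2d$, and has diameter at least $(\pi^{-1}\sqrt{\log R}-1)d$. By RSW, for large $R$ an occupied one exists with probability at most $1/2$. For $u=(2R)^is$ these events involve disjoint sets of hexagons, and we multiply the bounds. ∎

For $x_0<x_1<x_2<x_3<x_0+2\pi$, Cardy's function is the Möbius invariant
$$\Theta(x_0,\dots,x_3)=\frac{\int_{x_0}^{x_1}Q}{\int_{x_3-2\pi}^{x_1}Q},\qquad Q(x)=\prod_{j=1}^3\Big|\sin\frac{x_j-x}2\Big|^{-2/3}.$$
Polynomial rates in the Cardy–Smirnov theorem go back to [BCL, MNW]. We need uniformity over all domains, so we give a proof.

**Lemma 5.** There is $c_0\in(0,1)$ with the following property. If four boundary vertices have angles $x_0,\dots,x_3$ with cyclic gaps at least $1/10$, an occupied crossing joins the arcs $[x_0,x_1]$ and $[x_2,x_3]$ with probability $\Theta+O(r^{-c_0})$.

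*Proof.* Replace each endpoint by the midpoint $u_j$ of the corresponding extreme edge of its arc. This changes $\Theta$ by $O(r^{-1/2})$. The points $u_1,u_2,u_3$ divide $\partial\Omega$ into three arcs. Let $A_j$ be the one opposite $u_j$.

For a mid-edge $z$ of the hexagonal graph of $\overline\Omega$, let $\xi$ be a uniformly random set of half-edges whose odd-degree points are $z,u_1,u_2,u_3$. It consists of loops and two disjoint strands. Let $H_j(z)$ be the probability that a strand links $z$ to $u_j$, with the convention $H_j(u_i)=\mathbf 1_{i=j}$ for $i=1,2,3$. Put $F=\sum_j\tau^jH_j$, where $\tau=e^{2\pi i/3}$.

Khristoforov and Smirnov [KhS] prove that $H_j=0$ on $A_j$, that the crossing probability is $H_3(u_0)$, and that
$$\sum_{e\ni v}(z_e-v)F(z_e)=0\tag{3.2}$$
at each interior vertex $v$. Here $z_e$ is the midpoint of $e$.

Let $\Phi$ map $\mathbb D$ conformally onto the triangle with vertices $\tau^j$, with $\Phi(\phi^{-1}u_j)=\tau^j$. By the Schwarz–Christoffel formula, it suffices to show that $F(u_0)=\Phi(\phi^{-1}u_0)+O(r^{-c_0})$.

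*Step 1: continuity.* If $P$ is a path of half-edges from $z$ to $z'$, we claim that
$$|H_j(z)-H_j(z')|\le\mathbb P(P\text{ meets }A_j\text{ or is joined to it by occupied hexagons}).\tag{3.3}$$
Condition on a strand from $z$ to $u_j$, taken empty if $z=u_j$. The rest of $\xi$ is then the set of interfaces of a percolation in which the exterior is occupied along $A_j$ and vacant elsewhere, and the hexagons touching the strand are vacant. So the other strand meets $P$ with probability at most the right side of (3.3). If it misses $P$, then $\xi\mathbin\triangle P$ links $z'$ to $u_j$. As $\xi\mapsto\xi\mathbin\triangle P$ is a bijection, (3.3) follows by symmetry in $z,z'$.

Consequently $F$ differs by at most $Cd^{-c}$ at adjacent mid-edges at distance $d$ from $\partial\Omega$. Moreover,
$$\operatorname{osc}_{U(w,s)}F\le Cs^c\qquad(s\ge r^{-1/3}).\tag{3.4}$$
Indeed, if $u_j\in U(w,\sqrt s)$, then (3.3) and Lemma 4 give $H_j\ge1-Cs^c$ on $U(w,s)$. Otherwise two of the arcs miss $U(w,\sqrt s)$, and the same tools control the two corresponding functions. In both cases we conclude using $\sum_jH_j=1$.

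*Step 2: a holomorphic approximation.* Let $s=r^{-\beta}$, with $\beta>0$ small, and let $\rho=rs^4$. Take a smooth nonnegative bump $\chi$, scaled to radius $\rho$ and normalised so that $\sum_e\chi(z-z_e)=1+O(1/\rho)$. Put $\tilde F(z)=\sum_eF(z_e)\chi(z-z_e)$.

Let $z=\phi(w)$ with $|w|\le1-s$. By Koebe, the $\rho$-disc about $z$ is at distance at least $crs^2$ from $\partial\Omega$, its preimage has diameter $O(s^2)$, and $|\phi'(w)|\le Crs^{-3}$. Multiply (3.2) by $\chi(z-v)$ and sum over $v$. Writing $d_e$ for the edge vector, so that $|d_e|^2=1/3$, we get
$$\tfrac13\bar\partial\tilde F(z)=-\sum_e d_e^2F(z_e)\,\partial\chi(z-z_e)+O(\rho^{-2}).$$
Group the edges in triples around the vertices of one bipartite class. In each triple $\sum d_e^2=0$. Step 1 therefore gives $|\bar\partial\tilde F(z)|\le C\rho^{-1}(rs^2)^{-c}$.

For small $\beta$, the function $G(w)=\tilde F(\phi((1-s)w))$ thus satisfies
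$$|\bar\partial G|\le Cs^{-7}(rs^2)^{-c}\le Cs.$$
Subtracting the Cauchy transform of $\bar\partial G$ gives a holomorphic function $h$, continuous on $\overline{\mathbb D}$, with $|h-G|\le Cs$. By (3.4), for some $\epsilon=s^c$,
$$h(w)=F(z)+O(\epsilon)\qquad(|w|=1,\ z\in U(w,s)).\tag{3.5}$$

*Step 3: identification.* Let $g=h-\Phi$, which is uniformly bounded. On $\phi^{-1}(A_j)$ it is within $O(\epsilon)$ of the line $i\tau^j\mathbb R$. So $\operatorname{Re}(g^3)=O(\epsilon)$ on the whole circle, and therefore
$$g(w)^3=g(0)^3+O(\sqrt\epsilon)\qquad(|w|\le1-\sqrt\epsilon).$$
On the circle, (3.4), (3.5) and the Hölder continuity of $\Phi$ give $|g(w)-g(w')|\le C(|w-w'|+s)^c$. By Poisson's formula, $g((1-\sqrt\epsilon)w)=g(w)+O(s^c)$ for $|w|=1$.

Thus $g^3$ is constant on the circle up to $O(s^c)$. Since $g(\phi^{-1}u_1)=O(\epsilon)$, we get $g=O(s^c)$ with a smaller $c$. Now apply (3.5) at $u_0$. ∎

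### 3.2 One exploration step

Fix a boundary vertex $p$ and normalise $\phi(1)=p$. Let $I$ be a nonempty arc of boundary edges running counterclockwise from $p$, with angles $[0,\vartheta]$, where $\vartheta\le2\pi$. Let $u(\Omega,I)$ be the probability that an occupied path in $\Omega$ joins the hexagon of $0$ to a hexagon with an edge in $I$.

To *peel*, reveal the hexagon $H$ of $\Omega$ containing the boundary edge that follows $p$. Replace $\Omega$ by the component of $0$ in $\Omega\setminus H$. Its boundary consists of an arc of $\partial H$ and an arc of $\partial\Omega$.

Move $p$ to the start of this arc of $\partial H$ if $H$ is occupied, and to its end otherwise. Replace $I$ by its surviving part, together with the arc of $\partial H$ if $H$ is occupied. A hexagon of the new domain is joined to the old $I$ in the old domain exactly when it is joined to the new $I$ in the new domain. The new $\Omega$ and $p$ do not depend on $I$.

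Put
$$\kappa=r^{-c_0/12},\qquad\delta=\kappa^4.$$
Peel repeatedly, and stop when the next hexagon is not contained in $U(1,\delta)$. By (3.1), at least one hexagon is peeled. Call the result $(\Omega',p')$.

We have $\Omega'\supset\Omega\setminus U(1,\delta)$. By induction on the peeling steps, $\partial\Omega'$ consists of an *old arc* of $\partial\Omega$ and a *new arc* contained in $U(1,\delta)$, and $p'$ lies on the closed new arc. The old arc has angles $[x_-,x_+]\supset[2\delta,2\pi-2\delta]$.

Normalise the conformal map $\tilde\phi$ of $\Omega'$ so that $f=\phi^{-1}\circ\tilde\phi$ has $f'(0)=e^{-t}>0$. The new conformal radius is $r'=re^{-t}$. Let $W$ be the new angle of $p'$. Let $x'$ be the new angle of the point with old angle $x\in[x_-,x_+]$.

**Lemma 6.**

1. We have $W=O(\delta)$, $t=O(\delta^2)$, $x'=x+O(\delta)$, and
$$x'=x+\int\cot\frac{x'-y}{2}\,\mu(dy).\tag{3.6}$$
Here $\mu\ge0$ has mass $t$ and is supported on angles $y=O(\delta)$ with $0\le x'-y\le2\pi$.
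2. We have $t+W^2\ge c\delta^2$.
3. We have $\mathbb EW=O(\delta^3)$ and $\mathbb EW^2=6\,\mathbb Et+O(\delta^3)$. In particular, $\mathbb Et\asymp\delta^2$.

*Proof.* (1) Brownian motion from $0$ hits $U(1,\delta)$ before leaving $\Omega$ with probability $O(\delta)$. So the new arc has harmonic measure $O(\delta)$, and that of any subarc of the old arc changes by $O(\delta)$.

The measure $\mu(dy)=-\frac1{2\pi}\log|f(e^{iy})|\,dy$ is carried by the new arc, has density $O(\delta)$, and has mass $t$. The Schwarz integral formula for $\log(w/f(w))$ gives (3.6), which also fixes $x'$ as a real number.

For $x=\pi$, the harmonic measure estimates give $x'-y\equiv\pi+O(\delta)$ for $y$ on the new arc. So (3.6) yields $x'=\pi+O(\delta)$. The same estimates now give the remaining claims.

(2) Let $q=\phi^{-1}(p')$. The stopping rule and (3.1) give $|q-1|=(1+o(1))\delta$. Fix a small $\eta>0$.

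The map $f$ omits $q$. Apply Koebe's quarter theorem to $f$ followed by a rotated Koebe function. This gives $e^{-t}\le4|q|/(1+|q|)^2$. Hence $t\ge c\eta^2\delta^2$ if $1-|q|\ge\eta\delta$.

Otherwise, go from $q$ through the preimage of the next hexagon to a circle $|w-1|=\delta'$ with $\delta'>\delta$. Follow this circle to its nearer endpoint $e^{ix}$ on $\partial\mathbb D$. This is a crosscut of $f(\mathbb D)$ of diameter $O(\eta\delta)$. It cuts off harmonic measure $O(\eta\delta)$, so $W\equiv x'+O(\eta\delta)$ modulo $2\pi$.

Either $x=(1+o(1))\delta$, and then $x'\ge x$ by (3.6), or $x=2\pi-(1+o(1))\delta$, and then $x'\le x$. In both cases $|W|\ge\delta/2$ if $\eta$ is small.

(3) We use the martingale-observable method of [LSW2]. Take boundary vertices whose angles $(x_1,x_2,x_3)$ are within $o(1)$ of either $(\pi/2,\pi,3\pi/2)$ or $(\pi/3,\pi/2,\pi)$. The crossing probability from $[0,x_1]$ to $[x_2,x_3]$ is a martingale under peeling. Lemma 5 gives
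$$\mathbb E\,\Theta(W,x_1',x_2',x_3')=\Theta(0,x_1,x_2,x_3)+O(\delta^3).$$
Put $s_j=\cot(x_j/2)$ and $S=\sum_js_j$. At $x_0=0$ we have $|\partial_0\Theta|\asymp1$ and
$$\partial_0^2\Theta=\tfrac S3\,\partial_0\Theta,\qquad\sum_js_j\partial_j\Theta=-S\,\partial_0\Theta.$$
The first identity is $Q'(0)/Q(0)=S/3$. The second expresses Möbius invariance under the vector field
$$\cot\tfrac x2-\sin^2\tfrac x2\prod_j\big(\cot\tfrac x2-s_j\big).$$
This field is a linear combination of $1,\cos x,\sin x$. It equals $s_j$ at $x_j$ and $S$ at $0$.

Since $x_j'=x_j+ts_j+O(\delta^3)$, Taylor expansion yields
$$\mathbb EW+S\big(\tfrac16\mathbb EW^2-\mathbb Et\big)=O(\delta^3).$$
The two choices of $S$ differ by $1+\sqrt3+o(1)$. This gives both moment estimates, and (2) then gives $\mathbb Et\asymp\delta^2$. ∎

### 3.3 Proof of Theorem 3

Let $\lambda=5/48$ and $\mathcal L=3\partial_\vartheta^2+\cot(\vartheta/2)\partial_\vartheta$. For a small $\gamma>0$, fixed below, and a large $A=A(\gamma)$, define
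$$\psi_0=\sin(\vartheta/4)^{1/3},\qquad\psi_1=A\psi_0+\sin(\vartheta/2)-1.$$
Direct differentiation gives, on $(0,2\pi)$,
$$(\mathcal L+\lambda)\psi_0=0,\qquad(\mathcal L+\lambda+\gamma)\psi_1\ge A\gamma\psi_0+\frac1{2\sin(\vartheta/2)}-2\ge1.\tag{3.7}$$
Set
$$M^\pm(r,\vartheta)=r^{-\lambda}\big(\psi_0(\vartheta)\mp r^{-\gamma}\psi_1(\vartheta)\big).$$

Suppose that $\vartheta\ge\kappa$. Then $u(\Omega,I)=\mathbb E\,u(\Omega',I')$, where $I'$ has angular length $\vartheta'=b'-W$, with $b=\min(\vartheta,x_+)$. For $i=0,1$, put
$$\Delta_i=\mathbb E\big[e^{(\lambda+i\gamma)t}\psi_i(\vartheta')\big]-\psi_i(\vartheta).$$
We claim that
$$|\Delta_0|\le C\kappa\,\Delta_1.\tag{3.8}$$

*Case $\vartheta\le2\pi-\kappa$.* By (3.6),
$$\vartheta'=\vartheta-W+t\cot(\vartheta/2)+O(\delta^3\kappa^{-2}).$$
Near $\vartheta$, the $j$-th derivatives of $\psi_i$ are $O(\kappa^{-j})$. Taylor expansion and Lemma 6 give
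$$\Delta_i=\mathbb Et\cdot(\mathcal L+\lambda+i\gamma)\psi_i(\vartheta)+O(\delta^3\kappa^{-3}).$$
As $\delta^3\kappa^{-3}=\kappa\delta^2$, (3.8) follows from (3.7).

*Case $v:=2\pi-\vartheta<\kappa$.* Write $\vartheta'=\vartheta-W-J$, where $J=(\vartheta-b)+(b-b')$. By Lemma 6(1),
$$ct/\kappa\le J\le C\delta,\qquad vJ\le C\delta^2.$$
For the last bound, use (3.6) when $v\ge C\delta$, in which case $b=\vartheta$. Both $\psi_i$ are smooth near $2\pi$, with $\psi_0'(\vartheta)=O(v)$ and $\psi_1'(\vartheta)=-\frac12+O(v)$. Hence $\Delta_0=O(\delta^2)$ and $\Delta_1\ge c\delta^2/\kappa-C\delta^2$. This proves (3.8).

If $\gamma<c_0/12$ and $r$ is large, (3.8) gives
$$\mathbb EM^+(r',\vartheta')\le M^+(r,\vartheta),\qquad\mathbb EM^-(r',\vartheta')\ge M^-(r,\vartheta)\qquad(\vartheta\ge\kappa).\tag{3.9}$$
For small $\gamma$ and large $r$, we also have
$$M^+\ge\tfrac12r^{-\lambda-\gamma}\ \text{ for all }\vartheta,\qquad M^-\le0\ \text{ for }\vartheta<\kappa.\tag{3.10}$$

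We now prove that
$$c_*M^-\le u\le C_*M^+$$
for all $(\Omega,I)$ with $r\ge r_0$, by induction on the number of hexagons.

First suppose $r_0\le r\le200r_0$. The upper bound holds by (3.10) if $C_*$ is large. For the lower bound we may assume $\vartheta\ge\kappa$. Beurling's estimate then gives a path in $\Omega$ from $0$ to $I$ within distance $C(r_0)$ of $0$. So $u\ge c(r_0)$, and the lower bound holds if $c_*$ is small.

Next suppose $r>200r_0$. If $\vartheta\ge\kappa$, apply (3.9) and the induction hypothesis for $\Omega'$. If $\vartheta<\kappa$, the lower bound follows from (3.10).

For the upper bound when $\vartheta<\kappa$, take a domain $\Omega_0$ lying between the discs about $0$ of radii $r/200$ and $r/100$. By Koebe, $\Omega_0\subset\phi(\frac14\mathbb D)$. A path from $0$ to $I$ reaches $\partial\Omega_0$, and also crosses from outside $U(1,1/2)$ to $U(1,\kappa)$. Independence, Lemma 4 and the induction hypothesis give
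$$u(\Omega,I)\le C\kappa^c\,u(\Omega_0,\partial\Omega_0)\le CC_*\kappa^cr^{-\lambda}.$$
Choose $\gamma$ so small that $\kappa^c=o(r^{-\gamma})$. By (3.10), the last expression is at most $C_*M^+$ once $r_0$ is large, independently of $C_*$. This closes the induction.

Taking $\vartheta=2\pi$ gives $u(\Omega,\partial\Omega)\asymp r^{-5/48}$, and Theorem 3 follows. ∎

## 4. A preliminary count

We return to FP and FF, with $m$ large. A *final cluster* is an occupied cluster at time $\infty$ in FP, and the set burnt by one fire in FF. It *dies* when it freezes or burns; an unfrozen cluster never dies. We use the following elementary facts.

* Final clusters are disjoint and connected. One that is dead at time $t$ lies in $\omega(t)$.
* A connected set that is entirely occupied at some time lies in one final cluster.
* A connected set disjoint from $\Gamma$ that meets or is adjacent to $\Lambda(\Gamma)$ lies in $\Lambda(\Gamma)$.
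* The final clusters surrounding $0$ are nested.

The *position* of a final cluster surrounding $0$ is its first site among $0,1,2,\dots$. Positions increase strictly outwards.

### 4.1 Early freezings and fires

Put $T=t_c-(\varepsilon m)^{-3/4}$. In FP, consider the event
$$\text{every }\omega(T)\text{-cluster meeting }B_{5m}(z)\text{ has diameter}<m\text{ and fewer than }N\text{ sites}.\tag{4.1}$$
Its probability is arbitrarily close to 1 if $\varepsilon$ is small and then $m$ is large. Indeed, by (P1) and (P3), all these clusters have diameter at most $\sqrt\varepsilon m$, except with probability $C\varepsilon^{-1}e^{-c/\sqrt\varepsilon}$. Now apply (P4) and Theorem 3 in $O(1/\varepsilon)$ boxes of radius $2\sqrt\varepsilon m$. This adds an error of at most $C\varepsilon^{-1}\exp(-c\varepsilon^{-91/96})$.

For FF we need an explicit form of a coupling from [BN2].

**Lemma 7.** Let $T=t_c-\ell^{-3/4}$, with $\ell$ large. FF can be coupled with a birth process $\tilde\omega$ and independent impurities as in (P5), with $\upsilon=C(\ell/m)^{55/48}$, so that the following hold.

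1. A site outside all impurities is not burnt by time $T$, and has the same birth time in $\omega$ and $\tilde\omega$.
2. If $v\in D$ is not occupied at time $T$, then $v\notin\tilde\omega(T)$, or $v$ is covered by an impurity. In the second case its centre can be taken to be $v$, or to lie in a final cluster containing or adjacent to $v$.

*Proof.* Condition on the ignitions $(v_i,s_i)$ in $D\times[0,T]$, listed in time order. At step $i$, do nothing if $v_i$ is already burnt. Otherwise reveal the time-$s_i$ states of $v_i$, of its occupied cluster, and of that cluster's boundary.

Given the earlier steps, the birth times of unburnt sites are independent, and each is at most conditioned to exceed some value. So the radius of the revealed set about $v_i$ is stochastically dominated by one plus the radius of the cluster of a site in $\omega(s_i)$. With auxiliary randomness, we can bound it by a variable $\rho_i$ having exactly this law, independently of the earlier steps. Give each ignited site $v$ the impurity of radius $\max\{\rho_i:v_i=v\}$.

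At the end, the unrevealed birth times are still independent exponentials. Resample the revealed ones to get $\tilde\omega$. Properties 1 and 2 hold by construction.

By Theorem 3, (P1) and (P3), a site has an impurity of radius at least $n$ with probability at most
$$C\zeta(n\vee1)^{-5/48}\int_0^Te^{-cn(t_c-s)^{4/3}}ds\le C\zeta(n\vee1)^{-41/48}e^{-cn/\ell}.$$
Finally, $\zeta=m^{-55/48}$. ∎

### 4.2 Counting by disjoint occurrence

Fix a small universal $\varepsilon$ and a large universal $u_0$. Call an interval $[u,u+s]$ *basic* if $u\ge u_0$ and $s=\min(u,\varepsilon m)$. The next lemma refines the circuit counts in [LN, §4].

**Lemma 8.** Suppose an interval is covered by $n$ basic intervals, and let $k\ge1$. With probability at least $1-e^{-k}$, at most $C(n+k)$ final clusters surrounding $0$ have their position in it.

*Proof.* Let $T=t_c-(\varepsilon m)^{-3/4}$. For a basic interval $I$ of length $s$, define an event $E_I$ as follows.

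* In FF, a path joins $I$ to distance $s/2$ from $I$ and is vacant at time $T$ in the impurity model of Lemma 7.
* In FP, such a path is vacant in $\omega(T)$, or a connected subset of $\omega(T)$ with $N$ sites comes within distance $s$ of $I$.

By RSW, (P5) and (4.1), we have $\mathbb P(E_I)\le1-c$ when $\varepsilon$ is small.

List the clusters in question from the inside as $\mathcal C_1,\mathcal C_2,\dots$, with holes $\Lambda_i$. No path occupied at time $T$ joins $\mathcal C_i$ to $\mathcal C_{i+1}$. By duality, $\Lambda_{i+2}\setminus\Lambda_i$ contains a circuit around $0$ of sites not occupied at time $T$. This circuit meets the positive axis between the positions of $\mathcal C_i$ and $\mathcal C_{i+2}$, hence in one of the basic intervals $I$.

The circuit forces $E_I$. This occurrence is certified by the variables at sites of the circuit and of final clusters meeting or adjacent to it. In FF this is Lemma 7(2). In FP it holds because a born but unoccupied site is adjacent to a frozen cluster.

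All these certifying sites lie in $\Lambda_{i+3}\setminus\Lambda_{i-1}$. So the indices $i=2,6,10,\dots$ give disjoint certificates. By BK–Reimer, $j$ disjoint occurrences among the $n$ events $E_I$ have probability at most
$$\binom{j+n}{n}(1-c)^j\le C^n(1-c/2)^j.$$
Take $j$ to be a large multiple of $n+k$. ∎

## 5. Proof of Theorem 2

We find circuits in the birth process which no growing cluster can cross without acquiring a fixed fraction of $N$ sites. Related chains of touching clusters, and related uses of six arms, appear in [CN, KMS].

Let $T=t_c-(\varepsilon m)^{-3/4}$. Call $z$ *good* if (4.1) holds and some circuit in $B_{4m}(z)$ around $B_m(z)$ has the following property: each of its sites is in or adjacent to an $\omega(T)$-cluster with at least $\delta N$ sites. Goodness depends only on $\omega(T)\cap B_{7m}(z)$.

**Lemma 9.** For every $\eta>0$ there are $\varepsilon,\delta>0$ such that, for large $N$, each $z$ is good with probability at least $1-\eta$.

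*Proof.* We omit $z$ from the notation. Choose $\varepsilon$ so that (4.1) fails with probability at most $\eta/4$. In this proof colours refer to $\omega(T)$, and constants may depend on $\varepsilon$.

*Step 1: a circuit with few vacant sites.* By RSW and BK, there is $q$ such that $B_{3m}\setminus B_{2m}$ has at most $q$ disjoint vacant crossings, except with probability $\eta/4$.

Put $h=m/(q+1)$ and $A_i=B_{3m+ih}\setminus B_{2m-ih}$ for $0\le i\le q+1$. The maximal number of disjoint vacant crossings of $A_i$ is nonincreasing in $i$. So it has the same value $d\le q$ for some $A_i$ and $A_{i+1}$.

By Menger's theorem and duality, $A_i$ contains a circuit $\gamma$ around $B_m$ with at most $d$ vacant sites. Take $d$ disjoint vacant crossings of $A_{i+1}$. Each meets $\gamma$ in exactly one site, and these are all the vacant sites of $\gamma$.

*Step 2: these sites are far apart.* Suppose two of them are within distance $\rho\ll h$. Then an annulus with radii $3\rho$ and $h/2$, centred at one of $O((m/\rho)^2)$ grid points, is crossed by six disjoint paths. Four are vacant. The other two follow $\gamma$, and are occupied apart from at most $q$ sites.

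Sum over the dyadic annuli containing these exceptional sites, and apply (P2) in the at most $q+1$ remaining annuli. The total probability is at most
$$C(q)\,(m/\rho)^2\,\big(\log(m/\rho)\big)^q\,(\rho/m)^{5/2}.$$
Fix $\rho/m$ so that this is below $\eta/4$. Outside this event, each site of $\gamma$ is in or adjacent to an occupied cluster of diameter at least $\rho/2$.

*Step 3: such clusters have large volume.* For $C\le s\le m$, with probability at least $c$, a $4s\times s$ rectangle contains a connected occupied set that crosses it lengthwise and has at least $cs^{91/48}$ sites. This is the usual second-moment argument. Let $Y$ count the sites of the central square of side $s/3$ joined inside the rectangle to its top. By RSW, (P2) and Theorem 3,
$$\mathbb EY\ge cs^{91/48},\qquad\mathbb EY^2\le C\sum_{v,v'}\pi_1(s)\,\pi_1(1+|v-v'|)\le Cs^{91/24}.$$
Apply the Paley–Zygmund inequality, and add a lengthwise crossing of the top third by FKG.

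Put $\rho'=\rho/10$. A cluster of diameter at least $\rho/2$ meeting $B_{4m}$ crosses, in the short direction, one of $O((m/\rho)^2)$ fixed $3\rho'\times\rho'$ rectangles. Consider one of them, say with vertical crossings. Explore its successive leftmost disjoint occupied crossings. Their expected number is at most $C$, and every occupied crossing meets one of them.

Condition on the exploration up to one such crossing $\sigma$, with top endpoint $v$. For $s=4^{-j}\rho'$ and $1\le j\le J$, consider the four $4s\times s$ rectangles forming $B_{2s}(v)\setminus B_s(v)$. Ask that all four be crossed lengthwise, the top one by a connected set with at least $cs^{91/48}$ sites. Evaluate these events with all explored sites regarded as occupied. They are conditionally independent, and each has probability at least $c$.

If one occurs, follow the four crossings clockwise from the top. The top rectangle is unexplored, and the path meets $\sigma$ before any other explored site. So the cluster of $\sigma$ has at least $c(4^{-J}\rho')^{91/48}=:\delta N$ sites. The total failure probability is at most $C(m/\rho)^2(1-c)^J$, which is below $\eta/4$ for large $J$. ∎

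*Proof of Theorem 2.* An $\omega(T)$-cluster in $D$ with fewer than $N$ sites is entirely occupied at time $T$ in FP. Indeed, a frozen cluster blocking one of its sites would be a subset of it. Hence any final cluster that meets it or is adjacent to it contains it.

We may assume that $k$ is large. Tile the plane by squares of side $m$. A cluster as in the theorem visits a self-avoiding sequence of $\lfloor k/4\rfloor$ successively touching squares in $B_{km/2}(z)$, starting near $z$. There are at most $C8^k$ such sequences.

From each sequence select $\lfloor k/10^4\rfloor$ centres at mutual distances greater than $20m$. Their goodness events are independent. For $\eta$ small enough, a union bound shows that, with probability at least $1-Ce^{-k}$, at least half of the selected centres are good in every sequence.

The cluster crosses the circuit of each such good centre, and thereby acquires $\delta N$ sites. These sets of sites are disjoint. But a final cluster has at most $6N$ sites, which is a contradiction for large $k$. ∎

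A cluster surrounding $0$ with position $u$ extends to distance at least $u$ from the site $u$. Summing Theorem 2 over $z\in m\mathbb N$ therefore gives, in FP,
$$\mathbb P\big(\text{some final cluster surrounding }0\text{ has position in }[km,M-km]\big)\le Ce^{-ck}.\tag{5.1}$$
This includes $M=\infty$.

## 6. Proof of Theorem 1

The mechanism that produces the next cluster is that of [BN1, BN2, LN]. We impose good events at all scales at once, and locate each new hole from the actual death time of its cluster. This keeps the uncertainty about the hole from being amplified at each step.

### 6.1 Good events

Define
$$\ell_x=me^{-x},\qquad B(x)=B_{\ell_x},\qquad t_x=t_c+\ell_x^{-3/4},\qquad T_x=t_c-\ell_x^{-3/4}.$$
Larger $x$ means a smaller box and a later time $t_x$. By (P2), (P3) and Theorem 3, we have $L(t_y)\asymp\ell_y$ and
$$\frac{\ell_x^2\,\theta(t_y)}N\asymp e^{2(y/a-x)}\ \text{ in FP},\qquad\zeta\,\ell_x^2\,\theta(t_y)(t_y-t_c)\asymp e^{2(y/a-x)}\ \text{ in FF}.\tag{6.1}$$

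In FP let $\eta_y=\omega(t_y)$. In FF let $\eta_y$ consist of the sites of $\omega(t_y)$ not burnt by time $T_y$. By Lemma 7, this set contains an impurity model with $\ell=\ell_y$ and $\upsilon\le Ce^{-y}$.

Fix an integer $k\ge k_0(K)$, and put
$$x_0=1000k,\qquad X=\lfloor0.8\,a^{-1}\log m\rfloor,\qquad w(x)=k+\lceil\sqrt x\,\rceil.$$
Assume for now that $x_0\le X$. For an integer $x\in[x_0,X]$, write
$$w=w(x),\qquad y^-=\lfloor a(x-w)\rfloor,\qquad y^+=\lceil a(x+7w)\rceil,\qquad r=\ell_{x+4w}.$$
For large $k_0$ we have $w\le x/500$, $y^--w\ge2x$, $y^+\le0.82\log m$, and $B(x-w)\subset D$.

Let $G_x$ be the event that the following four statements hold, with $y$ ranging over integers.

**(a)** For $x-w\le y\le y^+$, no path in $\omega(t_y)$ joins $B(y+w)$ to the complement of $B(y)$.

**(b)** For $x+2w\le y\le y^+$, the set $\eta_y$ contains a circuit $\gamma_y\subset B(y-w)$ around $B(y)$, and a path $P_y$ from $\gamma_y$ to the complement of $B(x)$.

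**(c)** For $x-w\le y\le y^+$:

* In FP, every connected subset of $\omega(t_y)\cap B(y/a+w)$ has fewer than $N$ sites.
* In FF, no site of $B(y/a+w)$ whose $\omega(t_y)$-cluster has diameter at least $\ell_{y+2w}$ is ignited during $(T_y,t_y]$.

**(d)** Some connected set $S\subset\eta_{y^-}\cap B_{4r}$ meets every connected set of diameter at least $r/10$ that intersects $B_{2r}$. Moreover:

* In FF, a site of $S$ is ignited during $(t_{y^-},t_{y^+}]$.
* In FP, at some time $t^*\le t_{y^+}$, the set $\omega(t^*)\cap B_r$ has a connected subset of $N$ sites. Also, every connected subset of $\omega(t^*)$ with at least $N$ sites that meets $B_{2r}$ has diameter at least $r/10$.

For $x=x_0$ only, we also require:

**(e)** The set $\eta_{x-w}$ contains a circuit $\Gamma_0\subset B(x)$ around $B(x+w)$.

**Lemma 10.** We have $\mathbb P(G_x^c)\le Cxe^{-cw}$. Hence all the $G_x$ hold with probability at least $1-Ce^{-ck}$.

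*Proof.* There are $O(x)$ values of $y$. For each of them, (a) fails with probability at most $Ce^{-cw}$, by RSW.

The event in (b) is built from $O(x)$ crossings of rectangles of bounded aspect ratio and side at least $c\ell_{y-w}$. By (P1) or (P5), each crossing fails with probability at most $C\exp(-ce^{w/2})$.

For (c) in FP, (6.1) gives $\theta(t_y)|B(y/a+w)|\le Ce^{-2w}N$. By (P4), the failure probability is at most $C\ell_y/\ell_{y/a+w}\le Ce^{-w}$. In FF, the expected number of forbidden ignitions is at most $Ce^{-2w}e^{5w/24}$, by (6.1) and Theorem 3.

For (d), a net of boundedly many rectangle crossings, of mesh $r/100$, provides $S$, except with probability $Ce^{-w}$.

In FF, add to $S$ the set given by (P5)(3) in $B_r$, which meets the net. Ignitions after $t_{y^-}$ are independent of $\eta_{y^-}$. Since $y^+-y^-\ge18w$, their number on $S$ up to time $t_{y^+}$ is Poisson with mean at least
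$$ce^{-10w}e^{3(y^+-y^-)/4}\ge ce^w.$$

In FP, define $t^*$ by $\theta(t^*)|B_r|=2N$. By (6.1), $t_{y^-}<t^*<t_{y^+}$. Apply (P4) to $B_r$, and to boundedly many translates of $B_{r/2}$ chosen so that each set of diameter less than $r/10$ meeting $B_{2r}$ lies in one of them. The error is at most $C\ell_{y^-}/r\le Ce^{-w}$.

Finally, (e) follows from RSW in FP. In FF, take $cw$ annuli $B_{2n}\setminus B_n$ in $B(x)\setminus B(x+w)$ whose enlargements $B_{4n}\setminus B_{n/2}$ are disjoint. In each, ask for a circuit, taking into account only impurities centred in its enlargement. These events are independent, and each has probability at least $c$. By (P5)(4), the probability that an ignored impurity meets its annulus is at most $Cwe^{-(x-w)}$ in total. ∎

### 6.2 Deterministic consequences

Work on $G_x$. Call a dead cluster $\mathcal C$ *regular at level $z$* if
$$B(z+3w(z))\subset\Lambda(\mathcal C)\subset B(z).$$

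**Lemma 11 (shielding).** Let $x-w\le y\le y^+$. Let $\Gamma$ be a connected subset of a final cluster $\mathcal C$, with $\Lambda(\Gamma)\subset B(y/a+w)$. Let $Z\subset\eta_y\cap\Lambda(\Gamma)$ consist of sites whose $\omega(t_y)$-clusters have diameter at least $\ell_{y+2w}$.

Then no cluster other than $\mathcal C$ that is dead at time $t_y$ meets $Z$. Furthermore, $Z$ is occupied at time $t_y$ in either of these cases:

* $\mathcal C$ is not dead at time $t_y$;
* $Z$ is disjoint from $\mathcal C$ and, in FP, not adjacent to it.

*Proof.* Any other final cluster meeting or adjacent to $Z$ is disjoint from $\Gamma$, so it lies in $\Lambda(\Gamma)$.

In FP, (c) shows that it is not frozen at time $t_y$. So only $\mathcal C$ could have blocked a site of $Z$.

In FF, suppose it meets $Z$ and burns by time $t_y$. Since $Z\subset\eta_y$, it burns after $T_y$. Its ignition site lies in $\Lambda(\Gamma)$ and is joined to $Z$ in $\omega(t_y)$. This contradicts (c). ∎

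**Lemma 12 (the death time determines the hole).** Let $x+2w\le y<y^+$. Let $\Gamma\subset B(x)\cap B(y/a+w)$ be a circuit around $0$ that is not contained in $B(y+1)$ and is occupied at time $t_y$. If its final cluster $\mathcal C$ dies during $(t_y,t_{y+1}]$, then $\mathcal C$ is regular at level $y-w$.

*Proof.* By Lemma 11, the set $Z=(\gamma_y\cup P_y)\cap\Lambda(\Gamma)$ is occupied at time $t_y$. Each component of $Z$ is adjacent to $\Gamma$, because $\gamma_y\cup P_y$ is connected and leaves $\Lambda(\Gamma)$. So $Z\subset\mathcal C$, and
$$\Lambda(\mathcal C)\subset\Lambda(\gamma_y)\subset B(y-w).$$
Also $\mathcal C\subset\omega(t_{y+1})$. By (a), $\mathcal C$ misses $B(y+1+w)$. ∎

**Lemma 13 (the next death).** Suppose $\gamma_{y^-}\cup S$ is occupied at time $t_{y^-}$, and lies in a final cluster $\mathcal C$ that is not yet dead. Then $\mathcal C$ dies by time $t_{y^+}$, and is regular at an integer level in $[y^--w,y^+-w]$.

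*Proof.* In FF, (d) directly shows that $\mathcal C$ dies by time $t_{y^+}$.

In FP, consider the connected set of $N$ sites in (d). At time $t^*$ it is either occupied or has a blocked site. In both cases a frozen cluster meets $B_{2r}$. By (d), this cluster has diameter at least $r/10$, so it meets $S$ and equals $\mathcal C$.

Thus $\mathcal C$ dies during $(t_y,t_{y+1}]$ for some $y^-\le y<y^+$. Apply Lemma 12 with $\Gamma=\gamma_{y^-}$. Its hypotheses hold because $y^--w\ge2x\ge y/a+w$. ∎

### 6.3 Following the avalanche

Assume that all the $G_x$ hold.

**The first cluster.** Take $x=x_0$. By (a), the $\omega(t_{x-w})$-cluster of $\Gamma_0$ lies in $B(x-w)$. By (c), no site of $\Gamma_0$ is blocked or burnt by time $t_{x-w}$. So $\Gamma_0$ is occupied at that time, and lies in one final cluster $\mathcal C_1$. There are three cases.

* If $\mathcal C_1$ dies by time $t_{x+2w}$, it is regular at level $x$, by (a).
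* If it dies during $(t_{x+2w},t_{y^-}]$, Lemma 12 applies with $\Gamma=\Gamma_0$.
* Otherwise, let $P$ be the part of $P_{y^-}$ before it first meets $\Gamma_0$. By (d), $P$ meets $S$. By Lemma 11, the connected set $\gamma_{y^-}\cup P\cup S$ is occupied at time $t_{y^-}$. It is adjacent to $\Gamma_0$, so it lies in $\mathcal C_1$, and Lemma 13 applies.

In every case, $\mathcal C_1$ dies and is regular at an integer level $x_1\in[x_0,2ax_0]$.

**The induction step.** Suppose $\mathcal C_i$ is regular at level $x=x_i\le X$. Stop $P_{y^-}$ just before it first meets $\mathcal C_i$ in FF, or a neighbour of $\mathcal C_i$ in FP. Call this path $P$. It leaves $B_{4r}$, so it meets $S$.

Apply Lemma 11 with $\Gamma=\mathcal C_i$ and $Z=\gamma_{y^-}\cup P\cup S$. It shows that $Z$ is occupied at time $t_{y^-}$, and lies in a final cluster $\mathcal C_{i+1}\subset\Lambda(\mathcal C_i)$ that is not yet dead.

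The clusters $\mathcal C_i$ and $\mathcal C_{i+1}$ are adjacent in FF. In FP they have a common neighbour that is vacant forever. So no final cluster surrounding $0$ lies between them.

By Lemma 13, $\mathcal C_{i+1}$ dies and is regular at an integer level $x_{i+1}$ with
$$x_{i+1}\ge2x_i,\qquad|x_{i+1}-ax_i|\le C\big(k+\sqrt{x_i}\big).$$
The relative errors are summable, uniformly in $k$ and $m$:
$$\sum_i\Big|\log\frac{x_{i+1}}{ax_i}\Big|\le C\sum_i\Big(\frac k{x_i}+\frac1{\sqrt{x_i}}\Big)\le C.$$
Let $n$ be the first index with $x_n>X$. Then $x_1\asymp k$ and $x_n\asymp\log m$. Therefore
$$n=\frac{\log\log m-\log k}{\log a}+O(1).\tag{6.2}$$
The clusters $\mathcal C_2,\dots,\mathcal C_n$ lie in $B(x_0)$, so they belong to $\mathcal F$.

**Clusters inside $\mathcal C_n$.** All but at most one of the remaining inner clusters surrounding $0$ lie in $B_{\sqrt m}$. This is clear if $x_n\ge\frac12\log m$. Otherwise,
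$$B(0.6\log m)\subset\Lambda(\mathcal C_n)\subset B(X).$$
The event $G_X$ provides a circuit $\gamma_{y^-}\subset B(0.7\log m)$ and a path $P_{y^-}$. Apply Lemma 11 as in the induction step, without $S$. It shows that this circuit lies in the next final cluster surrounding $0$. All further ones lie inside the circuit, as claimed.

In FP, $|B_{\sqrt m}|<N$, so this box contains no frozen cluster.

In FF, by time $2\log m$ all sites of $B_{\sqrt m}$ are born and none is ignited, except with probability
$$Cm^{-1}+Cm^{-7/48}\log m\le Ce^{-ck}.$$
On this event, a burnt cluster contained in $B_{\sqrt m}$ and surrounding $0$ must contain $0$. Otherwise both it and its hole would be occupied at time $2\log m$, and would lie in the same final cluster.

So in both models at most two members of $\mathcal F$ lie inside $\mathcal C_n$.

**Clusters outside $\mathcal C_1$.** Their holes contain $\Gamma_0$, so their positions are at least $me^{-2x_0}$. In FF, members of $\mathcal F$ have position at most $Km$. In FP, (5.1) allows us to discard positions in $[km,M-km]$.

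The remaining positions lie in at most two intervals, each covered by $Ck$ basic intervals. By Lemma 8, there are at most $Ck$ such clusters, except with probability $Ce^{-ck}$.

**Conclusion.** Combining these bounds with (6.2) and Lemma 10, we obtain, with probability at least $1-Ce^{-ck}$,
$$\frac{\log\log m-\log k}{\log a}-C\ \le\ |\mathcal F|\ \le\ \frac{\log\log m}{\log a}+Ck.\tag{6.3}$$

It remains to treat $x_0>X$, when $k\ge c\log m$. The lower bound in (6.3) is then trivial for large $C$. The interval $[u_0,km]$ is covered by $Ck$ basic intervals, and at most $u_0+1$ clusters have smaller position. So Lemma 8 and (5.1) give the upper bound directly.

Thus (6.3) holds for every $k\ge k_0$. Taking $k$ to be a small multiple of $j$ gives the upper tail in Theorem 1. Taking $k$ to be a small multiple of $a^j$ gives the lower tail. ∎
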